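# Random half-dimensional sections of the sphere: a proof of the Klartag–Regev–Grupel conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an asymptotic formula for the measure of $A\cap H$, where $A\subset S^{n-1}$ is any set of measure at least $e^{-c\sqrt n}$ and $H$ is a random half-dimensional subspace. The formula fails with probability at most $e^{-c\sqrt n}$. It implies the conjecture of Klartag and Regev on sampling by mutually orthogonal subspaces, in the stronger form due to Grupel. As an application, the two-way classical communication cost of estimating a quantum expectation value in dimension $n$ to accuracy $\varepsilon$ is $\Theta(\sqrt n/\varepsilon)$ for all $n^{-1/2}\le\varepsilon\le1/2$.

## 1. Introduction

Let $\sigma$ and $\sigma_H$ be the uniform probability measures on $S^{n-1}$ and $S^{n-1}\cap H$, and let $P_H$ be the orthogonal projection onto $H$. A *random half-dimensional subspace* is a Haar-distributed subspace of dimension $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$. All sets, functions and protocols are Borel.

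### Previous results

Strengthening a lemma of Raz [R], Klartag and Regev [KR] proved that if $\sigma(A)\ge e^{-cn^{1/3}}$, then $\sigma_H(A)/\sigma(A)\in[0.9,1.1]$ with probability at least $1-Ce^{-cn^{1/3}}$. Spherical caps show that the exponent $1/3$ is sharp. They proposed that the lower bound extends to exponent $1/2$ for the average of $\sigma_H(A)$ and $\sigma_{H^\perp}(A)$. Grupel stated a stronger version.

**Conjecture** ([G, Conjecture 1.1]). *There are universal constants $C,c,c'>0$ such that, whenever $\sigma(A)\ge e^{-c\sqrt n}$,*
$$\mathbb P\Big(\sqrt{\sigma_H(A)\,\sigma_{H^\perp}(A)}\ge0.9\,\sigma(A)\Big)\ge1-Ce^{-c'\sqrt n}.$$

Grupel proved this for sets that depend on $O(\sqrt n)$ directions, and noted that caps rule out any scale beyond $\sqrt n$.

The conjecture implies that deciding between $x\in H$ and $x\in H^\perp$, the Vector-in-Subspace problem, requires $\Omega(\sqrt n)$ bits of communication. Wang [W] recently proved this consequence by another route. That proof uses a cancellation over a complete partition into rectangles, which need not hold in any one rectangle. To my knowledge, for general sets neither form of the conjecture was known beyond the scale $n^{1/3}$.

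### New results

The main theorem says that a random half-dimensional subspace sees every set of measure at least $e^{-c\sqrt n}$ as a mixture of caps.

**Theorem 1.** *There are universal constants $C,c>0$ with the following property. Let $n\ge2$ and $\log n\le s\le c\sqrt n$, and let $f:S^{n-1}\to[0,e^s]$ satisfy $\int f\,d\sigma=1$. Then there is a probability measure $\pi$ on $\{v\in\mathbb R^n:|v|^2\le Cs\}$, depending only on $f$ and $s$, such that a random half-dimensional subspace $H$ satisfies*
$$\left|\log\int f\,d\sigma_H-\log\int e^{|P_Hv|^2-|v|^2/2}\,d\pi(v)\right|\le\frac{Cs}{\sqrt n}$$
*with probability at least $1-e^{-s}$.*

**Corollary 2.** *Under the same assumptions, with probability at least $1-2e^{-s}$,*
$$\Big(\int f\,d\sigma_H\int f\,d\sigma_{H^\perp}\Big)^{1/2}\ge e^{-Cs/\sqrt n}.$$
*In particular, the Conjecture is true.*

*Proof.* Apply Theorem 1 to $H$ and to $H^\perp$. The exponent $|P_Hv|^2-|v|^2/2$ changes sign, so by Cauchy–Schwarz the product of the two $\pi$-integrals is at least 1. For the Conjecture, take $f=1_A/\sigma(A)$ and let $s$ be a small multiple of $\sqrt n$. Bounded $n$ is absorbed in $C$. ∎

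Corollary 2 concerns a single set, so it yields information bounds, and these add over independent instances. In the problem $\mathrm{Est}_{n,\varepsilon}$, Alice holds $x\in S^{n-1}$ and Bob holds a symmetric matrix $M$ with $\|M\|_{op}\le1$. Bob must output $\langle Mx,x\rangle$ to within $\varepsilon$, with probability at least $2/3$.

**Theorem 3.** *For $n^{-1/2}\le\varepsilon\le1/2$, the two-way public-coin communication complexity of $\mathrm{Est}_{n,\varepsilon}$ is $\Theta(\sqrt n/\varepsilon)$.*

The upper bound is essentially due to Raz [R] and Gosset–Smolin [GS]. The lower bound is new. The two-way bounds I know of are $\Omega(\sqrt n)$ from [W] and $\Omega(\varepsilon^{-2})$ from Gap-Hamming [CR], which are tight at the two ends of the range. Combining the $n^{1/3}$ information bound of [KLLRX] with the gap-majority lemma of [SY] would give only $n^{1/3}\varepsilon^{-4/3}$.

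### Method and credit

We follow the scheme of Klartag's power-law central limit theorem [K]. There, the integral of a density over a random affine subspace is treated as a function on the orthogonal group. Derivatives of the logarithm of a Gaussian convolution are expressed as moments of a reweighted measure. Concentration on the group then shows that the integral is nearly constant.

We have no log-concavity, but an entropy bound on the same reweighted measure controls the *second* derivative. This gives an improved hypercontractive inequality for subgaussian densities (§2). With concentration on the orthogonal group, it shows that their affine sections are nearly constant (§§3–5). Every density is then split into translated subgaussian pieces (§6).

Lemma 5 is a mean-field inequality in the spirit of Eldan [E] and Eldan–Ledoux [EL]. Decompositions into pieces with controlled linear marginals appear in [GSTW] and [W]. Wang also bounds the Hermite tensors of subgaussian pieces, by an induction with a quadratic loss in the degree. Our argument needs the sharp dependence on the degree in (2) below.

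**Conventions.** The dimensions $n,N$ are assumed large. The constants $C,c$ may change from line to line. They may depend on the parameter $L$ below, which is a numerical constant in every application. We write $\gamma$ for the standard Gaussian measure and $G$ for a standard Gaussian vector.

## 2. Hypercontractivity for subgaussian densities

Let $S,L\ge1$. Call $f:\mathbb R^N\to[0,e^S]$ **$(S,L)$-tame** if
$$\int e^{\langle w,x\rangle}f\,d\gamma\le e^{L|w|^2}\quad\text{for all }w.$$
In particular $\int f\,d\gamma\le1$. Put $Q_tf(z)=\mathbb Ef(tz+\sqrt{1-t^2}\,G)$. For a function $b$, let $b_j$ be its Hermite component of degree $j$, so that $Q_tb=\sum t^jb_j$.

**Theorem 4.** *Let $f$ be $(S,L)$-tame, let $q\ge2$, and set $t=(24Lq)^{-1/2}$. Then*
$$\|Q_tf\|_{L^q(\gamma)}\le Ce^{CS/q}.\tag{1}$$
*If $b$ takes values in a Euclidean space and $|b|\le f$, then for integers $1\le k\le S$ and $0\le j\le k$,*
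$$\|b_j\|_{L^2(\gamma)}\le C^k(S/k)^{j/4}.\tag{2}$$

The usual level-$k$ inequality has exponent $j/2$ in place of $j/4$. Let $\psi(x)=x-\log(1+x)$, and let $D(\cdot)$ denote relative entropy with respect to $\gamma$.

**Lemma 5.** *Let $h\ge0$ be smooth, with $h,\nabla h,\nabla^2h$ bounded. Suppose that everywhere*
$$\nabla^2h\succeq-\tfrac12I,\qquad\operatorname{Tr}\psi(\nabla^2h)\le B,$$
*and that $\mathbb Eh(a+G)\le B+|a|^2/24$ for all $a\in\mathbb R^N$. Then $\log\int e^h\,d\gamma\le CB$.*

*Proof.* Let $\varphi,u$ be smooth and bounded, with bounded first and second derivatives, and let $\nu\propto e^\varphi\gamma$ be a probability measure. For a bounded vector field $V$ with bounded derivative, integration by parts gives
$$\mathbb E_\nu\langle y-\nabla\varphi(y),V(y)\rangle=\mathbb E_\nu\operatorname{div}V.\tag{3}$$
If $\nabla^2u\succeq-I/2$, then $y\mapsto y+\nabla u(y)$ is a diffeomorphism. By a change of variables and (3), the image $\nu'$ of $\nu$ satisfies
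$$D(\nu')=D(\nu)+\mathbb E_\nu\Big[\langle\nabla\varphi,\nabla u\rangle+\tfrac12|\nabla u|^2+\operatorname{Tr}\psi(\nabla^2u)\Big].\tag{4}$$

*Step 1: truncating the Hessian.* Let $\tilde h(z)=\min_y\{h(y)+|z-y|^2/2\}$, so that $0\le\tilde h\le h$. At $z=y+\nabla h(y)$, with $A=\nabla^2h(y)$,
$$\tilde h(z)=h(y)+\tfrac12|\nabla h(y)|^2,\qquad\nabla\tilde h(z)=\nabla h(y),\qquad\nabla^2\tilde h(z)=A(I+A)^{-1}.$$
For $x\ge-1/2$ we have $(x/(1+x))^2\le\min\{1,C\psi(x)\}$. Hence $\varphi=3\tilde h$ satisfies
$$\|\nabla^2\varphi\|_{op}\le3,\qquad\|\nabla^2\varphi\|_{HS}^2\le CB.\tag{5}$$
Let $\mu\propto e^h\gamma$, and let $\mu'$ be its image under $y\mapsto y+\nabla h(y)$. By (4), $D(\mu')\le D(\mu)+\frac32\mathbb E_\mu|\nabla h|^2+B$. The Gibbs variational principle and $h\ge0$ give
$$\log\int e^\varphi d\gamma\ge\mathbb E_{\mu'}\varphi-D(\mu')\ge3\,\mathbb E_\mu h-D(\mu)-B\ge\log\int e^hd\gamma-B.$$
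It remains to bound $\log\int e^\varphi d\gamma=\mathbb E_\nu\varphi-D(\nu)$, where $\nu\propto e^\varphi\gamma$. Put $J=\mathbb E_\nu|\nabla\varphi|^2$.

*Step 2: a reverse log-Sobolev inequality.* Apply (4) with $u=-\varphi/6$. Using $D(\nu')\ge0$, (5), and $\psi(x)\le x^2$ for $|x|\le1/2$, we obtain
$$D(\nu)\ge J/6-J/72-CB\ge J/8-CB.$$

*Step 3: interpolation.* Let $Z\sim\nu$ be independent of $G$. Put $a=\nabla\varphi(Z)$ and
$$Z_\theta=a+\cos\theta\,(Z-a)+\sin\theta\,G.$$
Differentiate $\mathbb E\varphi(Z_\theta)$, then use (3) in $Z$ and Gaussian integration by parts in $G$. The two terms containing $\Delta\varphi(Z_\theta)$ cancel, leaving
$$\frac d{d\theta}\mathbb E\varphi(Z_\theta)=-\sin\theta\,(1-\cos\theta)\,\mathbb E\langle\nabla^2\varphi(Z_\theta),\nabla^2\varphi(Z)\rangle_{HS}.$$
Integrate over $[0,\pi/2]$. By (5) and $\varphi\le3h$,
$$\mathbb E_\nu\varphi\le3\,\mathbb Eh(a+G)+CB\le J/8+CB.$$
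Together with Step 2, this proves the lemma. ∎

*Proof of Theorem 4.* Put $F=1+Q_tf$ and $h=q\log F\ge0$. Let $\rho_z$ be the probability measure with $\gamma$-density
$$y\mapsto\big(1+f(tz+\sqrt{1-t^2}\,y)\big)/F(z).$$
Differentiating the Gaussian kernel twice gives
$$\nabla^2h(z)=\kappa\,(\operatorname{Cov}\rho_z-I),\qquad\kappa=\frac{qt^2}{1-t^2}\le\frac12.$$
Thus $\nabla^2h\succeq-I/2$. Gaussians maximize entropy for a given covariance, so
$$\operatorname{Tr}\psi(\nabla^2h)\le\operatorname{Tr}\psi(\operatorname{Cov}\rho_z-I)\le2D(\rho_z)\le2\log(1+e^S)\le4S.$$
By Jensen's inequality and tameness,
$$\mathbb Eh(a+G)\le q\log\big(1+\mathbb Ef(ta+G)\big)\le q\log\big(2e^{Lt^2|a|^2}\big)\le q+|a|^2/24.$$
Lemma 5 with $B=4S+q$ gives (1).

By positivity of $Q_t$ and Hölder's inequality,
$$\sum_jt^j\|b_j\|_2^2\le\int f\,Q_tf\,d\gamma\le e^{S/q}\|Q_tf\|_q\le Ce^{CS/q}.$$
Taking $q=2S/k$ gives (2). ∎

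## 3. Subgaussian pieces and tails of tensors

**Lemma 6.** *Let $\eta$ be $\gamma$ or the uniform probability measure on $\sqrt n\,S^{n-1}$. Let $f\le e^s$ be a probability density with respect to $\eta$, where $s\ge1$. Then there are a probability density $g$, a unit vector $e$, and $r\in[0,\sqrt{8s}]$ such that, with $v=re$:*

1. *$g\le e^{6s}f$;*
2. *$g$ vanishes outside the slab $|\langle x,e\rangle-r|\le2$;*
3. *$\int\exp\langle w,x-v\rangle\,g\,d\eta\le2\exp|w|^2$ for all $w$.*

*Proof.* We have $\Lambda(w):=\log\int e^{\langle w,x\rangle}f\,d\eta\le s+|w|^2/2$. So $\Lambda(w)-|w|^2$ attains its maximum at some $w_0$. Comparison with $w=0$ gives $\Lambda(w_0)\ge|w_0|^2$ and $|w_0|^2\le2s$. Set $v=2w_0=re$, with $e$ arbitrary if $w_0=0$.

By maximality, the density $f^*=e^{\langle w_0,x\rangle-\Lambda(w_0)}f$ satisfies $\int e^{\langle w,x-v\rangle}f^*d\eta\le e^{|w|^2}$. It therefore has mean $v$ and covariance at most $2I$. By Chebyshev's inequality it gives the slab mass at least $1/2$. Let $g$ be $f^*$ conditioned on the slab. Properties 2 and 3 follow. On the slab,
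$$\langle w_0,x\rangle-\Lambda(w_0)\le|w_0|^2+2|w_0|\le5s,$$
which gives property 1. ∎

For a symmetric $k$-tensor $T$, let $T[x^l]$ be the tensor obtained by contracting $l$ slots with $x$. For a symmetric matrix $P$, let $T[P^j]$ be obtained by contracting $j$ pairs of slots with $P$. Norms of tensors are Hilbert–Schmidt norms.

The polynomial $T[x^k]$ is harmonic exactly when $T$ is traceless. In that case it has pure Hermite degree $k$, and
$$\mathbb E\,T[G^k]^2=k!\,\|T\|^2.\tag{6}$$

**Lemma 7.** *Let $1\le k\le S$ and $p=S/k$. Let $T$ be a traceless symmetric $k$-tensor on $\mathbb R^N$ with*
$$\|T[e^l]\|\le Kp^{(k-l)/4}\quad\text{for all unit vectors }e\text{ and all }0\le l\le k.$$
*For each $0\le i\le k$, a uniform $z\in S^{N-1}$ satisfies, with probability at least $1-2e^{-S}$,*
$$\|T[z^i]\|\le C^kK\,(S/N)^{i/2}p^{(k-i)/4}.$$

*Proof.* Let $Y(x)=T[x^i]$, and suppose that $E=\{\|Y\|>y\}$ has $\gamma(E)>e^{-S}$ for some $y>0$. Apply Lemma 6 to $1_E/\gamma(E)$, obtaining $g$ and $v$.

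If $X\sim g\gamma$, then $X-v$ has $\gamma$-density $\tilde g(x)=g(x+v)e^{-\langle v,x\rangle-|v|^2/2}$. By properties 1 and 2, $\tilde g\le e^{7S+2r-r^2/2}\le e^{9S}$. Hence $\tilde g/2$ is $(9S,1)$-tame.

Put $b(x)=\tilde g(x)Y(x+v)/\|Y(x+v)\|$, with $b=0$ where $\tilde g=0$. Since $X\in E$ almost surely,
$$y\le\mathbb E\|Y(X)\|=\sum_{l+j=i}\binom il\int\big\langle T[v^l,x^j],b(x)\big\rangle\,d\gamma.$$
The polynomial $T[v^l,x^j]$ has pure Hermite degree $j$. By (6) and (2), the corresponding integral is at most
$$\sqrt{j!}\,|v|^lKp^{(k-l)/4}\cdot C^kp^{j/4}\le C^kKS^{i/2}p^{(k-i)/4}.$$
Here we used $j!\le k^j=(S/p)^j$ and $|v|^2\le8S$.

Thus $\|Y(G)\|\le C^kKS^{i/2}p^{(k-i)/4}$ with probability at least $1-e^{-S}$. To finish, write $G=|G|z$. The radius is independent of $z$, and exceeds $\sqrt N/2$ with probability at least $1/2$. ∎

## 4. Spherical harmonics of tame functions

Call $g:S^{N-1}\to[0,e^S]$ **$(S,L)$-tame** if $\int e^{\sqrt N\langle w,\theta\rangle}g\,d\sigma\le e^{L|w|^2}$ for all $w$. We repeatedly use the inequality
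$$e^{ax}\le1+e^{a'x}\qquad(0\le a\le a',\ x\in\mathbb R).\tag{7}$$
The standard facts on spherical harmonics used below can be found in [Mü].

**Lemma 8.** *Let $1\le k\le S\le N/8$ and $p=S/k$. Let $g$ be $(S,L)$-tame on $S^{N-1}$, and let $b$ be real with $|b|\le g$. Write the degree-$k$ harmonic component of $b$ as $T[\theta^k]$, with $T$ symmetric and traceless. Then for all unit vectors $e$ and all $0\le l\le k$,*
$$\|T[e^l]\|\le C^k(N/k)^{k/2}p^{(k-l)/4}.$$

*Proof.* *Step 1.* We first show that the spherical harmonic components of $b$ satisfy
$$\|b_j\|_{L^2(\sigma)}\le C^kp^{j/4}\qquad(0\le j\le k).\tag{8}$$
This step needs only $k\le S\le N$.

By (7), the function $\frac12g(x/|x|)1_{|x|\le2\sqrt N}$ is $(S,4L)$-tame on $\mathbb R^N$. Let $\tilde b$ be the same extension of $b$. For a homogeneous harmonic polynomial $Y$ of degree $j$,
$$\int Y\tilde b\,d\gamma=\tfrac12\,\mathbb E\big[|G|^j1_{|G|\le2\sqrt N}\big]\int Yb\,d\sigma.$$
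The expectation is at least $\frac12(\sqrt N/2)^j$, while $\|Y\|_{L^2(\gamma)}\le(3N)^{j/2}\|Y\|_{L^2(\sigma)}$. So (8) follows from (2) by duality.

*Step 2.* Write $\theta=ue+\sqrt{1-u^2}\,\omega$ with $\omega\in S^{N-2}$. Under $\sigma$, the variables $u$ and $\omega$ are independent. Let $\lambda$ be the law of $u$. Separation of variables decomposes $b_k$ into mutually orthogonal harmonics of degree $k$:
$$b_k(\theta)=\sum_{j=0}^k\chi_j(u)Z_j(\omega).$$
Here $\chi_j$ is $(1-u^2)^{j/2}$ times a Gegenbauer polynomial of degree $k-j$, normalized by $\int\chi_j^2d\lambda=1$. The function $Z_j$ is the degree-$j$ harmonic component of $\omega\mapsto\int\chi_j\,b\,d\lambda(u)$.

Let $T^{(j)}$ be the tensor of the $j$th summand. The homogeneous extension of that summand has degree at most $k-j$ in $\langle x,e\rangle$. Hence $T^{(j)}[e^l]=0$ for $j>k-l$. By (6) and $\mathbb E|G|^{2k}\le(3N)^k$,
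$$\|T[e^l]\|\le\sum_{j\le k-l}\|T^{(j)}\|\le C^k(N/k)^{k/2}\sum_{j\le k-l}\|Z_j\|_2.\tag{9}$$
It suffices to show that $C^{-k}g_j$ is $(S,8L)$-tame on $S^{N-2}$, where $g_j(\omega)=\int|\chi_j|\,g\,d\lambda(u)$. Indeed, (8) then gives $\|Z_j\|_2\le C^kp^{j/4}$, and (9) proves the lemma.

*Step 3.* Clearly $g_j\le e^S$. For $w\perp e$, Cauchy–Schwarz gives
$$\int e^{\sqrt{N-1}\langle w,\omega\rangle}g_j\,d\sigma(\omega)\le\Big(\int\chi_j^2\,g\,d\sigma\Big)^{1/2}\Big(\int e^{2\sqrt{N-1}\langle w,\omega\rangle}g\,d\sigma\Big)^{1/2}.$$
In the last integral, the region $|u|\le1/2$ contributes at most $1+e^{16L|w|^2}$, by (7). The rest contributes at most $e^S\cdot2e^{-N/8}\cdot e^{2|w|^2}$. So this integral is at most $4e^{16L|w|^2}$.

The function $\chi_j^2$ is a polynomial of degree at most $2k$ in $\xi=u\sqrt{N/k}$. Under $\lambda$, the density of $\xi$ is at least $ce^{-k}$ on $[-1,1]$. Hence $\int_{-1}^1\chi_j^2\,d\xi\le C^k$. Expanding in Legendre polynomials gives $\chi_j^2\le C^k(1+\xi^{2k})$. Tameness gives $\int\xi^{2k}g\,d\sigma\le C^k$. Therefore $\int\chi_j^2g\,d\sigma\le C^k$, as required. ∎

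## 5. Affine sections are nearly constant

Let $z$ be uniform on $S^{N-1}$, and let $F$ be a uniform $d$-dimensional subspace of $z^\perp$, where $N/3\le d\le N-2$. Define
$$R_tg(z,F)=\int g\big(tz+\sqrt{1-t^2}\,\omega\big)\,d\sigma_F(\omega).$$

**Proposition 9.** *Let $\log N\le S\le c\sqrt N$. Let $g_u:S^{N-1}\to[0,e^S]$ be a measurable family, and let $\lambda$ be a probability measure on the parameter $u$. Suppose that $\bar g=\int g_u\,d\lambda$ is $(S,L)$-tame and that $|t(u)|\le\tau:=\sqrt{S/N}$. Then, with probability at least $1-e^{-S/2}$,*
$$\left|\int R_{t(u)}g_u(z,F)\,d\lambda(u)-\int\bar g\,d\sigma\right|\le\frac{CS}{\sqrt N}.$$

*Proof.* Expand each $g_u$ in spherical harmonics. Degree zero contributes $\int\bar g\,d\sigma$.

**Degrees above $S$.** Two independent points of the same section have inner product $t^2+(1-t^2)\xi$, where $\xi$ is a coordinate of a uniform point of $S^{d-1}$. By the Funk–Hecke formula, $R_t^*R_t$ acts on degree $k$ as the scalar $\mathbb E\mathcal P_k(t^2+(1-t^2)\xi)$. Here $\mathcal P_k$ is the normalized Gegenbauer polynomial, given by Laplace's formula
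$$\mathcal P_k(x)=\mathbb E\big(x+\mathrm i\sqrt{1-x^2}\,\zeta\big)^k,$$
where $\zeta$ is a coordinate of a uniform point of $S^{N-2}$.

The quantity in parentheses has modulus at most $\min\{1,|x|+|\zeta|\}$. For $k>S$ and $|t|\le\tau$, the scalar is therefore at most
$$\mathbb E(t^2+|\xi|+|\zeta|)^S\le(CS/N)^{S/2}\le e^{-8S}.$$
By Minkowski's inequality, the total contribution of these degrees has $L^2$ norm at most $e^{-3S}$. Its absolute value is at most $e^{-S}\le1/N$, except with probability $e^{-4S}$.

**Degrees $1\le k\le S$.** Put $p=S/k$ and $P=P_F$. For a symmetric $2j$-tensor $V$,
$$\int V[\omega^{2j}]\,d\sigma_F=\frac{(2j-1)!!}{d(d+2)\cdots(d+2j-2)}\,V[P^j].$$
By the binomial theorem, degree $k$ contributes
$$\sum_{i+2j=k}a_{ij}\,T^{ij}[z^i,P^j],\qquad0\le a_{ij}\le C^k\frac{k!}{i!\,j!}\Big(\frac SN\Big)^{i/2}N^{-j}.\tag{10}$$
Here $T^{ij}$ is the tensor of the degree-$k$ component of
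$$b=\int(t(u)/\tau)^i(1-t(u)^2)^j\,g_u\,d\lambda(u).$$

Fix $i,j$ and write $T=T^{ij}$. Since $|b|\le\bar g$, Lemmas 7 and 8 apply. Except with probability $2(j+1)e^{-S}$ over $z$, they give
$$\|T[z^{k-2r}]\|\le C^k(N/k)^{k/2}(S/N)^{k/2-r}p^{r/2}\qquad(0\le r\le j).\tag{11}$$
Fix such a $z$.

We now use concentration on the orthogonal group. Haar measure on $SO(N-1)$, with the Hilbert–Schmidt metric, satisfies log-Sobolev and Poincaré inequalities with constant $C/N$ [Me, Chapter 5]. By [AS], it follows that
$$\|\phi\|_q\le\|\phi\|_2+C\sqrt{q/N}\,\|\nabla\phi\|_q$$
for Lipschitz $\phi$ and $q\ge2$. Write $P=OP_0O^{\mathsf T}$ with $O$ uniform in $SO(z^\perp)$; this map is 2-Lipschitz. For a tensor-valued polynomial $\Phi$, apply the last inequality to $\|\Phi(P)\|$, and the Poincaré inequality to each coordinate of $\Phi(P)$. This gives
$$\|\Phi(P)\|_{L^q}\le\|\mathbb E\Phi(P)\|+C\sqrt{q/N}\,\big\|\,\|D\Phi(P)\|_{HS}\big\|_{L^q}.\tag{12}$$

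As in [AW], we iterate this inequality. Let $\Phi_r(P)$ be the $2r$-tensor $T[z^i,P^{j-r}]$ restricted to $z^\perp$, and put $l=j-r$. Then $\|D\Phi_r\|_{HS}\le l\,\|\Phi_{r+1}\|$ for $r<j$, and $\Phi_j$ is constant.

For $x\perp z$ we have $\mathbb E\langle Px,x\rangle^l=\kappa_l|x|^{2l}$ with $0\le\kappa_l\le1$. Since $T$ is symmetric and traceless, $\mathbb E\Phi_r$ is the restriction to $z^\perp$ of
$$\kappa_l\,T[z^i,(I-zz^{\mathsf T})^l]=(-1)^l\kappa_l\,T[z^{k-2r}].$$
Iterating (12) with $q=2p$ yields
$$\|\Phi_0\|_{L^{2p}}\le\sum_{r+l=j}\frac{j!}{l!}\Big(\frac{Cp}N\Big)^{r/2}\|T[z^{k-2r}]\|.$$
Insert (10) and (11), and use $k=i+2l+2r$:
$$a_{ij}\|\Phi_0\|_{L^{2p}}\le C^k\sum_{r+l=j}\frac{k!}{i!\,l!}\,k^{-k/2-r}\Big(\frac S{\sqrt N}\Big)^{i+r}\Big(\frac SN\Big)^l.$$
Since $k^i/i!\le e^k$ and $k^l/l!\le e^k$,
$$\frac{k!}{i!\,l!}\,k^{-k/2-r}\le e^{2k}k^{k/2-i-l-r}=e^{2k}k^{-i/2}\le e^{2k}.$$
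By Markov's inequality, $|\Phi_0|\le e^k\|\Phi_0\|_{L^{2p}}$ except with probability $e^{-2S}$. On this event, since $k\le2(i+j)$,
$$a_{ij}\,\big|T^{ij}[z^i,P^j]\big|\le(CS/\sqrt N)^{i+j}.$$
For $S\le c\sqrt N$, the sum over $(i,j)\ne(0,0)$ is at most $CS/\sqrt N$. The total failure probability is at most $CS^3e^{-S}\le e^{-S/2}$. ∎

## 6. Proof of Theorem 1

**Decomposition.** Start with the remainder $f_*=f$. While $\int f_*\,d\sigma>e^{-5s}$, apply Lemma 6 to $f_*/\int f_*\,d\sigma$, with parameter $6s$, in the variable $x=\sqrt n\,\theta$. This gives a probability density $g\le e^{41s}f_*$. Replace $f_*$ by $f_*-e^{-41s}g$.

The process stops after $M\le e^{41s}$ steps, with
$$f=e^{-41s}\sum_{j=1}^Mg^{(j)}+f_*,\qquad f_*\ge0,\qquad\int f_*\,d\sigma\le e^{-5s}.\tag{13}$$
Each piece satisfies $g^{(j)}\le e^{42s}$ and has a centre $v_j$ with $|v_j|^2\le48s$. Let $\pi=\frac1M\sum_j\delta_{v_j}$. Put $S=200s$, $N=n-1$ and $m=\dim H$.

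**One piece.** Fix a piece $g$ with centre $v=re$. Write $a=|P_He|^2=\frac12+\eta$. By concentration on the sphere,
$$|\eta|\le C\sqrt{S/n}\tag{14}$$
except with probability $e^{-S}$. Condition on such a value of $a$.

Write $P_He/\sqrt a=\sqrt a\,e+\sqrt{1-a}\,z$, with $z$ a unit vector in $e^\perp$. Then $H$ is the orthogonal sum of the line through $P_He$ and $F=H\cap e^\perp$, and $F\perp z$. By invariance under rotations fixing $e$, the pair $(z,F)$ has the law used in §5, with $d=m-1$.

Let $\rho_m(\xi)=c_m(1-\xi^2)^{(m-3)/2}$ be the density of a coordinate on $S^{m-1}$, where $c_m=\sqrt{m/2\pi}\,(1+O(1/m))$. A uniform point of $S^{n-1}\cap H$ is
$$\xi\big(\sqrt a\,e+\sqrt{1-a}\,z\big)+\sqrt{1-\xi^2}\,\omega,$$
with $\xi\sim\rho_m$ and $\omega\sim\sigma_F$ independent. For unit $y\perp e$ put $g_u(y)=g(ue+\sqrt{1-u^2}\,y)$, and let $d\lambda=\rho_n(u)\,du$. Substituting $u=\sqrt a\,\xi$ gives
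$$\int g\,d\sigma_H=\int\ell(u)\,R_{t(u)}g_u(z,F)\,d\lambda(u),\tag{15}$$
where
$$\ell(u)=\frac{\rho_m(u/\sqrt a)}{\sqrt a\,\rho_n(u)},\qquad t(u)=u\sqrt{\frac{1-a}{a(1-u^2)}}.$$

Only the slab $|\sqrt n\,u-r|\le2$ contributes, and we set $t(u)=0$ outside it. On the slab, $t(u)^2\le2u^2\le S/N$ and $nu^2=r^2+O(\sqrt S)$. Taylor expansion and (14) give
$$\log\ell(u)=nu^2\eta+O\big(nu^2\eta^2+nu^4+u^2+|\eta|+1/n\big)=r^2\eta+O(S/\sqrt n).\tag{16}$$
Note that $r^2\eta=|P_Hv|^2-|v|^2/2$.

Let $\bar g=\int g_u\,d\lambda$, a probability density on $S^{N-1}$. For $w\perp e$, inequality (7) and property 3 of Lemma 6 give
$$\int e^{\sqrt N\langle w,y\rangle}\bar g\,d\sigma(y)\le1+\int e^{2\sqrt n\langle w,\theta\rangle}g\,d\sigma(\theta)\le3e^{4|w|^2}.$$
So $\bar g/3$ is $(S,4)$-tame, and Proposition 9 applies to the family $g_u/3$. The integrand in (15) is nonnegative, so by (16),
$$\int g\,d\sigma_H=\exp\Big(|P_Hv|^2-\tfrac12|v|^2+O(s/\sqrt n)\Big).\tag{17}$$
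Statements (14) and (17) hold together except with probability $2e^{-100s}$.

**Summation.** By a union bound, (14) and (17) hold for all pieces except with probability $2e^{-59s}$. By Markov's inequality, $\int f_*\,d\sigma_H\le e^{-3s}$ except with probability $e^{-2s}$. These two probabilities sum to at most $e^{-s}$.

On the good event, (14) gives $\big||P_Hv_j|^2-|v_j|^2/2\big|\le s$ for every $j$. So $f_*$ contributes a relative error $O(e^{-2s})$ to $\int f\,d\sigma_H$. Also $Me^{-41s}\in[1-e^{-5s},1]$. Since $s\ge\log n$, both errors are $O(s/\sqrt n)$. Summing (17) according to (13) proves the theorem. ∎

## 7. Proof of Theorem 3

### Upper bound

We use Raz's protocol with $s=C\sqrt n/\varepsilon$. The players share $\lceil e^{C's}\rceil$ independent Gaussian vectors. With probability at least $0.99$, one of them satisfies $\alpha:=\langle G,x\rangle\in[\sqrt s,\sqrt s+1]$. Alice sends the index of the first such vector, using $O(s)$ bits. Bob outputs $(\langle MG,G\rangle-\operatorname{Tr}M)/s$.

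The selected vector is $\alpha x+G'$, with $G'$ standard Gaussian on $x^\perp$. So the root mean square error is $O((\sqrt s+\sqrt n)/s)$. Since $\varepsilon\ge n^{-1/2}$, this is at most $\varepsilon/10$ for large $C$.

### One block

Let $m$ be large and even. Let $H\subset\mathbb R^m$ be a random half-dimensional subspace, and put $U_H=2P_H-I$. Let $\mu_0,\mu_+,\mu_-$ be the laws of $(X,H)$ when $X$ is uniform on the unit sphere of $\mathbb R^m$, $H$, $H^\perp$ respectively. Put
$$\mu=\tfrac12\mu_0+\tfrac14\mu_++\tfrac14\mu_-,\qquad u=\langle U_HX,X\rangle.$$

**Lemma 10.** *There are $c,\delta>0$ with the following property. Let $(X,H)\sim\mu$, and suppose that the conditional law of $W$ given $(X,H)$ has the product form $p_w(X)q_w(H)\,\kappa(dw)$. If*
$$\iota:=I(X;W\mid H)+I(H;W\mid X)\le c\sqrt m,$$
*then $\mathbb E\big(u-\alpha(W,X)-\beta(W,H)\big)^2\ge\delta$ for all square-integrable $\alpha,\beta$.*

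*Proof.* A subscript $0$ refers to the input law $\mu_0$. Let $\tau$ indicate the mixture component. Since $W$ is independent of $\tau$ given $(X,H)$,
$$I(X;W\mid H)\ge I(X;W\mid H,\tau)\ge\tfrac12I_0(X;W\mid H)\ge\tfrac12I_0(X;W).$$
The same holds with $X$ and $H$ exchanged, so $I_0(X;W)+I_0(H;W)\le2\iota$.

Discard those $w$ for which $p_w$ or $q_w$ has integral zero, and normalize the other $p_w,q_w$ to be probability densities. Then $\kappa$ becomes the law of $W$ under $\mu_0$. Under $\mu_0$ and given $W=w$, the variables $X,H$ are independent with densities $p_w,q_w$. Discarding can only lower the probabilities computed below under $\mu_\pm$.

Suppose that the mean square error is less than $\delta$. Put $c_w=\mathbb E_0[\alpha\mid W=w]$. Conditional independence and $\mathbb E_0u^2\le2/m$ give
$$\mathbb E_0(\alpha-c_W)^2+\mathbb E_0(\beta+c_W)^2=\mathbb E_0(\alpha+\beta)^2\le4\delta+4/m.$$
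Also $\mathbb E_0\log_+p_W(X)+\mathbb E_0\log_+q_W(H)\le2\iota+2$.

Take $s=c_1\sqrt m$, with $c_1$ so small that Corollary 2 applies and its lower bound is at least $1/2$. Define
$$A_w=\{p_w\le e^{s/2},\ |\alpha-c_w|\le\tfrac14\},\qquad B_w=\{q_w\le e^{s/2},\ |\beta+c_w|\le\tfrac14\}.$$
For small $c,\delta$, Markov's inequality shows that $\mathcal E=\{X\in A_W,\ H\in B_W\}$ has $\mathbb P_0(\mathcal E)\ge3/4$. So for a set of $w$ of $\kappa$-measure at least $1/2$, both $\int_{A_w}p_w$ and $\int_{B_w}q_w$ are at least $1/2$.

For such $w$, apply Corollary 2 to the normalization of $p_w1_{A_w}$. It gives
$$\tfrac12\Big(\int_{A_w}p_w\,d\sigma_H+\int_{A_w}p_w\,d\sigma_{H^\perp}\Big)\ge\tfrac14$$
outside a set of $H$ of Haar measure $2e^{-s}$. The integral of $q_w1_{B_w}$ over that set is at most $2e^{-s/2}\le1/4$.

Hence $\mathcal E$ has probability at least $1/32$ under $(\mu_++\mu_-)/2$. Under this law $|u|=1$, while $|\alpha+\beta|\le1/2$ on $\mathcal E$. The mean square error under $\mu$ is thus at least $1/256$, a contradiction for small $\delta$. ∎

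### Many blocks

We use the standard direct-sum bound for information [BBCR], and a variance argument in the spirit of the gap-majority lemma of Sawettamalya and Yu [SY].

Let $(X_i,H_i)$, $1\le i\le r$, be independent with law $\mu$, where $rm\le n$. Write $\mathbf X,\mathbf H$ for the two tuples. Give Alice $x=\mathbf X/\sqrt r$ and Bob $M=\bigoplus U_{H_i}$, both padded with zeros. Then
$$r\langle Mx,x\rangle=Y:=\sum_iu_i,\qquad u_i=\langle U_{H_i}X_i,X_i\rangle.$$
Consider a deterministic protocol of cost $\Gamma$ with transcript $\Pi$, after which Bob outputs a bounded estimate $\hat Y$. We claim that, for a universal $c_2>0$,
$$\Gamma\le c_2r\sqrt m\quad\Longrightarrow\quad\mathbb E(Y-\hat Y)^2\ge c_2r.\tag{18}$$

Put $W_i=(\Pi,X_{<i},H_{>i})$. Transcripts define rectangles, so the law of $W_i$ given $(X_i,H_i)$ has the product form of Lemma 10. Independence of the blocks gives $I(X_i;W_i\mid H_i)\le I(X_i;\Pi\mid X_{<i},\mathbf H)$. By the chain rule, these terms sum to at most $\Gamma$. Symmetrically, $\sum_iI(H_i;W_i\mid X_i)\le\Gamma$. So Lemma 10 applies to at least half of the indices.

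Let $\Delta_i$ be the component of $u_i$ orthogonal in $L^2$ to all functions $\alpha(W_i,X_i)+\beta(W_i,H_i)$. We have just shown that $\sum_i\|\Delta_i\|_2^2\ge\delta r/2$.

By the rectangle property, $H_{\le i}$ and $X_{>i}$ are independent given $(W_i,X_i)$. Likewise, $X_{\ge i}$ and $H_{<i}$ are independent given $(W_i,H_i)$. Therefore
$$\mathbb E[\Delta_i\mid\Pi,\mathbf X,H_{>i}]=0=\mathbb E[\Delta_i\mid\Pi,X_{<i},\mathbf H].$$
It follows that $\Delta_i$ is orthogonal to $\hat Y$, and to $u_j$ and $\Delta_j$ for all $j\ne i$. Hence $\langle Y-\hat Y,\Delta_i\rangle=\|\Delta_i\|_2^2$. Bessel's inequality gives $\mathbb E(Y-\hat Y)^2\ge\sum_i\|\Delta_i\|_2^2$, which proves (18).

Now take any protocol for $\mathrm{Est}_{n,\varepsilon}$. Taking the median of a constant number of runs reduces its failure probability to a small constant $\delta_0$. Fix its coins so that it fails with probability at most $\delta_0$ on our distribution. Let $\hat Y$ be $r$ times its output, clipped to $[-K\sqrt r,K\sqrt r]$. Since $\mathbb EY^4\le3r^2$,
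$$\mathbb E(Y-\hat Y)^2\le2r\big(3/K^2+4K^2\delta_0+\varepsilon^2r\big).$$
Choose $K$ large, and then $\delta_0$ and $c_3$ small. The right side is then less than $c_2r$ whenever $r\le c_3/\varepsilon^2$.

If $\varepsilon^2\le c_3$, take $r=\lfloor c_3/\varepsilon^2\rfloor$ and $m=2\lfloor n/(2r)\rfloor$. Since $n/r\ge1/c_3$, the block dimension $m$ is large. By (18), $\Gamma>c_2r\sqrt m\ge c\sqrt n/\varepsilon$.

If $c_3<\varepsilon^2\le1/4$, the protocol solves Vector-in-Subspace. It therefore needs $\Omega(\sqrt n)=\Omega(\sqrt n/\varepsilon)$ bits, by [W], or by Corollary 2 and Grupel's reduction [G]. ∎

## References

- [AS] S. Aida, D. Stroock, *Moment estimates derived from Poincaré and logarithmic Sobolev inequalities*, Math. Res. Lett. 1 (1994).
- [AW] R. Adamczak, P. Wolff, *Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order*, Probab. Theory Related Fields 162 (2015).
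- [BBCR] B. Barak, M. Braverman, X. Chen, A. Rao, *How to compress interactive communication*, SIAM J. Comput. 42 (2013).
- [CR] A. Chakrabarti, O. Regev, *An optimal lower bound on the communication complexity of Gap-Hamming-Distance*, SIAM J. Comput. 41 (2012).
- [E] R. Eldan, *Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations*, arXiv:1612.04346.
- [EL] R. Eldan, M. Ledoux, *A dimension-free reverse logarithmic Sobolev inequality for low-complexity functions in Gaussian space*, arXiv:1903.07093.
- [G] U. Grupel, *Sampling on the sphere by mutually orthogonal subspaces*, arXiv:1607.03714.
- [GS] D. Gosset, J. Smolin, *A compressed classical description of quantum states*, arXiv:1801.05721.
- [GSTW] U. Girish, M. Sinha, A. Tal, K. Wu, *Fourier growth of communication protocols for XOR functions*, FOCS 2023.
- [K] B. Klartag, *Power-law estimates for the central limit theorem for convex sets*, J. Funct. Anal. 245 (2007).
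- [KLLRX] I. Kerenidis, S. Laplante, V. Lerays, J. Roland, D. Xiao, *Lower bounds on information complexity via zero-communication protocols and applications*, SIAM J. Comput. 44 (2015).
- [KR] B. Klartag, O. Regev, *Quantum one-way communication is exponentially stronger than classical communication*, arXiv:1009.3640.
- [Me] E. Meckes, *The Random Matrix Theory of the Classical Compact Groups*, Cambridge University Press, 2019.
- [Mü] C. Müller, *Spherical Harmonics*, Lecture Notes in Math. 17, Springer, 1966.
- [R] R. Raz, *Exponential separation of quantum and classical communication complexity*, STOC 1999.
- [SY] P. Sawettamalya, H. Yu, *Gap-majority lemmas in communication complexity*, arXiv:2607.07396.
- [W] C. Wang, *Tight bounds on the randomized communication complexity of Vector-in-Subspace*, arXiv:2610.30052.
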